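\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\Gr}{\mathbb{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ddc}{dd^c}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{Laminar currents and geometric intersection\\ in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(Z_n)$ be a sequence of varieties in a compact K\"ahler manifold whose curvature is at most proportional to the volume, for instance images of $\P^s$. We show that the woven currents obtained as limits of two such sequences intersect geometrically, in arbitrary codimension. This requires an integrability condition, which is automatic for bounded super-potentials and is nearly optimal. In complementary dimensions, the intersection points of the varieties equidistribute to the wedge product.

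We deduce that the main Green currents of a regular polynomial automorphism, or of a K\"ahler automorphism with simple action on cohomology, are laminar whatever their codimension.
\end{abstract}

\section{Introduction}

Consider an invertible holomorphic dynamical system $f$ in dimension $k$, and two varieties $H_+$, $H_-$ of dimensions $s$ and $k-s$. In good cases $f^{-n}(H_+)$ and $f^n(H_-)$, suitably normalized, converge to invariant currents $T_+$ and $T_-$, the Green currents. Three questions then arise. Are $T_\pm$ \emph{laminar}, that is, made of pieces of complex manifolds which do not cross? Is the measure $T_+\wedge T_-$ obtained by intersecting these pieces? Is it the limit distribution of $f^{-n}(H_+)\cap f^n(H_-)$? These questions motivated Dinh's article \cite{Di}. On surfaces, the theory was built by Bedford--Lyubich--Smillie \cite{BLS} and Dujardin \cite{Du04,Du06}.

In higher dimension, Dinh proved that limits of images of $\P^s$ in a projective manifold are weakly laminar, or \emph{woven}: they are made of pieces of manifolds, which may cross \cite[Th.~5.1]{Di}. He deduced that the Green currents of a regular polynomial automorphism are woven, and laminar in codimension~1 \cite[Cor.~5.6]{Di}. A local criterion of de Th\'elin \cite{dT1} gave the same conclusions for K\"ahler automorphisms with simple action on cohomology \cite{dTD} and for H\'enon-like maps \cite{BDR}. Dujardin showed that, in Dinh's theorem, the pieces of size less than $r$ carry a mass $O(r^2)$ \cite{Du12}.

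All these works obtain laminarity only in codimension~1. Geometric intersection is known for uniformly woven currents and for currents of bidimension $(1,1)$. The general case is Question~1.3 of \cite{Du22}, see also \cite{Zh}. The mass estimate does not settle it: on a surface one integrates by parts once and loses a factor $r^{-2}$, but $s$ integrations lose $r^{-2s}$. The equidistribution of periodic points in higher dimension was obtained by other means \cite{DS16,LZ}.

\medskip
In the first part of this article, we consider the size $e^{-u}$ of the largest graph contained in a variety around a given point. We show that $u$ is plurisubharmonic up to a fixed multiple of the curvature, even across the singularities (Theorem~\ref{size}). This recovers Dinh's theorem and the estimate $O(r^2)$ on any compact K\"ahler manifold. Above all, it lets us estimate the small pieces against a singular current with a \emph{single} integration by parts, in any codimension.

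In the second part, we take two limits $T$, $T'$ of varieties $Z_n$, $Z'_n$ with curvature at most proportional to the volume. We prove that $T\wedge T'$ is the geometric intersection of $T$ and $T'$, as soon as the limit curvature of each sequence has finite energy with respect to the other current (Theorem~\ref{inter}). This always holds when $T$ and $T'$ have bounded super-potentials. In complementary dimensions, the normalized intersections of $Z_n$ and $Z'_n$ converge to $T\wedge T'$. This answers Dujardin's question for the currents of Dinh's theorem. One might hope that it is enough for $T\wedge T'$ to be well defined and for the curvatures to have zero density. Example~\ref{solenoid} shows that this is false, even when the energy only just diverges. Our theorem is global: we do not treat currents defined only in an open set.

In the last part, we remove the word ``weakly'' from Dinh's result on regular automorphisms, and from its K\"ahler analogue. The main Green currents are laminar in every codimension, and are made of Pesin stable and unstable manifolds (Theorem~\ref{green}). When $X$ is projective, the other two questions above also get a positive answer, with no genericity assumption on $H_\pm$. The convergence for generic $H_\pm$ goes back to \cite{DS06}.

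\section{Some definitions}

Throughout, $(X,\omega)$ is a compact K\"ahler manifold of dimension $k$, $1\le s\le k-1$ and $\ddc=\frac{i}{\pi}\partial\bar\partial$. Positivity is meant in the strong sense. We write $\|T\|$ for the mass of a current and $\{T\}$ for its class. On $X\times X$, we denote by $\pi_1,\pi_2$ the projections, by $\Delta$ the diagonal, and we set $\Omega:=\pi_1^*\omega+\pi_2^*\omega$. The constants $c,C>0$ may change from line to line.

\subsection{Woven and laminar currents}

Let $\Gr$ be the bundle of $s$-planes tangent to $X$. A \emph{box} is a chart $(z,w)\in\C^s\times\C^{k-s}$ defined near $\{|z|\le1,|w|\le1\}$. The planes at points with $|z|,|w|<1$ which are graphs of a linear map $\sigma$ with $\|\sigma\|<1$ form an open set $\cU\subset\Gr$. We identify it with the unit ball of the norm $\max(|z|,|w|,\|\sigma\|)$, and write $t\cU$ for the ball of radius $t$. The graph of a holomorphic map $g$ lifts to $\Gr$ by $\hat g(z):=(z,g(z),Dg(z))$.

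Fix a box, a ball $\Ball(a,3r)\subset\C^s$ and a Lipschitz constant. A \emph{plaque} is a graph $\Gamma$ over this ball with $\hat g$ valued in $\overline\cU$, together with a \emph{weight} $\chi:\Gamma\to[0,1]$ which has the given Lipschitz constant and is supported over $\overline\Ball(a,r)$. These plaques form a compact metric space, called a \emph{family}. A positive closed current $T$ is \emph{woven} if it has a \emph{representation}
\begin{equation}\label{rep}
T=\sum_b\int\chi[\Gamma]\,d\lambda_b(\Gamma,\chi),
\end{equation}
where the $\lambda_b$ are finite positive measures on countably many families.

A current is \emph{uniformly laminar} if it is locally an integral of pairwise disjoint graphs over a fixed ball. We say that $T$ is \emph{laminar} if it is an increasing limit of currents, each uniformly laminar in an open set of full mass \cite{BLS,Di}. Two plaques are \emph{compatible} if they have the same germ at each common point.

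\begin{lemma}\label{compatible}
If, after removing a null set, any two plaques in \eqref{rep} are compatible, then $T$ is laminar.
\end{lemma}

\begin{proof}
Exhaust the measure $\lambda=\sum\lambda_b$ by increasing compact sets $\mathcal K_i$ of compatible plaques, each contained in finitely many families. Choose nested finite collections $\mathcal Q_i$ of disjoint open sets, with diameters tending to $0$, whose unions have full mass for $T$. The currents
$$T_i:=\sum_{Q\in\mathcal Q_i}\int_{\mathcal K_i}\Big(\inf_{\Gamma\cap Q}\chi\Big)[\Gamma\cap Q]\,d\lambda$$
increase to $T$. When the infimum is positive, $\Gamma\cap Q$ is closed in $Q$. The plaques of $\mathcal K_i$ through a point $x\in Q$ have the same germ there. By compactness, the pieces passing near $x$ are $\mathcal C^1$-close to this germ. They are therefore graphs over a common small ball, and two of them are disjoint or equal.
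\end{proof}

\subsection{Curvature and size}

A \emph{variety} is an analytic set $Z\subset X$ of pure dimension $s$. It is given with a surjective, generically injective holomorphic map $\varphi:Y\to Z$, where $Y$ is a compact manifold of pure dimension $s$. Let $Y^\circ$ be the set where $\varphi$ is an immersion, and $\hat\varphi:Y^\circ\to\Gr$ the Gauss map.

Let $E$ be the tautological bundle on $\Gr$, with the metric induced by $\omega$. Fix $A$ such that $\hat\omega:=c_1(\det E^*)+A\omega$ is a K\"ahler form on $\Gr$ dominating $\omega$. In local coordinates on $Y$, set $J:=\|\partial_1\varphi\wedge\dots\wedge\partial_s\varphi\|$. The current
$$\Theta:=\ddc\log J+A\varphi^*\omega$$
is globally defined, and equals $\hat\varphi^*\hat\omega$ on $Y^\circ$. Since $\log J$ is locally bounded above, $\Theta$ is positive on $Y$. We call $R_Z:=\varphi_*\Theta$ the \emph{curvature current} of $Z$. It is closed, $R_Z\ge[Z]\wedge\omega$, and its mass is
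$$\kappa(Z):=\int_Yc_1(K_Y)\wedge\varphi^*\omega^{s-1}+A\int_Z\omega^s.$$
For a sequence $(Z_n)$, we set $v_n:=\int_{Z_n}\omega^s$, $T_n:=v_n^{-1}[Z_n]$ and $R_n:=v_n^{-1}R_{Z_n}$. We will assume
\begin{enumerate}
\item[(H1)] $\kappa(Z_n)=O(v_n)$.
\end{enumerate}
This holds when $Y_n=\P^s$, or when $K_{Y_n}$ is negative. For irreducible curves, it means that the genus is $O(v_n)$.

Fix finitely many boxes such that the sets $\frac14\cU_j$ cover $\Gr$. Let $\xi$ be a germ of $s$-dimensional submanifold, with tangent plane $\hat\xi\in\cU_j$. It is the graph of a germ $g$ at a point $z_0$. Let $\rho_j(\xi)\in(0,1]$ be the radius of the largest ball centred at $z_0$ to which $g$ extends with $\hat g$ valued in $\cU_j$. There is a constant $C_0$ such that
\begin{equation}\label{compare}
\rho_j(\xi)\le C_0\,\rho_l(\xi)\qquad\text{if }\hat\xi\in\tfrac12\cU_j\cap\tfrac12\cU_l.
\end{equation}
Indeed, by Cauchy's estimates, $\hat g$ varies by $O(\eps)$ on $\Ball(z_0,\eps\rho_j)$. For a small uniform $\eps$, this piece of graph lifts into $\cU_l$. Its projection in the box $l$ has an almost constant differential, with uniformly bounded inverse. So the projection is injective and covers a ball of radius $c\rho_j$.

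Choose smooth functions $\tau_j\le0$ on $\Gr$, with $\tau_j=0$ on $\frac14\cU_j$ and $\tau_j\le-\log C_0$ outside $\frac13\cU_j$. Define
$$u(\xi):=\max\big\{-\log\rho_j(\xi)+\tau_j(\hat\xi)\ :\ \hat\xi\in\tfrac12\cU_j\big\}\ge0.$$
By \eqref{compare}, the indices with $\hat\xi\notin\frac13\cU_j$ can be omitted. So, along a submanifold, $u$ is locally a maximum over a fixed set of indices. The \emph{size} $e^{-u}$ is comparable to $\rho_j$ whenever $\hat\xi\in\frac12\cU_j$. We also regard $u$ as a function on $Y^\circ$.

\subsection{Wedge product and energy}

Let $T,T'$ be positive closed currents of dimensions $s,s'$, with $s+s'=k+m$ and $m\ge0$. In a chart, set $A_\eps(x,y):=(x,(y-x)/\eps)$. We use the following result of Dinh--Sibony \cite{DS18}. Every sequence $\eps\to0$ has a subsequence along which $(A_\eps)_*(T\otimes T')$ converges in all charts, to the local expressions of a current on the tangent bundle. If this limit is annihilated by $\omega(x)^{m+1}$, it is the pull-back of a positive closed current on $X$ of class $\{T\}\smile\{T'\}$. When this happens for all limits, with the same current on $X$, we denote that current by $T\wedge T'$. This product is local. It is the usual one when a factor has continuous super-potentials \cite{DNV}.

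We write $\Gamma\cdot\Gamma'$ for the intersection current of two plaques which meet properly. For varieties of complementary dimensions, $Z\cdot Z'$ is the measure which counts, with multiplicities, the isolated intersections of a local branch of $Z$ with a local branch of $Z'$.

Let $\beta\ge0$ be a $(1,1)$-form on $X\times X$, obtained near $\Delta$ by gluing the forms $\ddc|x-y|^2$ of finitely many charts with a partition of unity. Set $\Omega_\eps:=\Omega+\eps^{-2}\beta$. Where $\dist(x,y)=O(\eps)$, this form is uniformly comparable to $\Omega+\eps^{-2}\ddc|x-y|^2$ in any fixed chart. For positive closed currents $R,S$ whose dimensions add up to $k-1+m$, define
$$N_\eps(R,S):=\int_{\{\dist<\eps\}}(R\otimes S)\wedge\Omega_\eps^{k-1}\wedge\Omega^m,\qquad \cE(R,S):=\int_0^1N_\eps(R,S)\,\frac{d\eps}{\eps}.$$
The finiteness of the \emph{energy} $\cE(R,S)$ depends only on $R$ and $S$ near the intersection of their supports. For a measure $R$ on a surface, it means that the local potentials of $S$ are $R$-integrable.

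Finally, let $\alpha$ be a smooth form in the class $\{S\}$. If $S$ has \emph{bounded super-potentials} \cite{DS10,DNV}, then
\begin{equation}\label{bounded}
|\langle S-\alpha,\Phi\rangle|\le C(\|\Phi^+\|+\|\Phi^-\|)
\end{equation}
for all smooth real forms with $\ddc\Phi=\Phi^+-\Phi^-$ and $\Phi^\pm$ positive closed. This inequality is all that we use. For $S=(\omega+\ddc g)^q$ with $g$ bounded, it follows from one integration by parts.

\section{Size of varieties and woven limits}

\begin{theorem}\label{size}
There are constants $B,C$, depending only on $(X,\omega)$ and $s$, such that for every variety $Z$ the function $u$ is integrable on $Y$ and
$$\ddc u+B\Theta\ge0\ \text{ on }Y,\qquad \int_{\{u\ge t\}}\varphi^*\omega^s\le Ce^{-2t}\kappa(Z)\ \text{ for }t\ge0.$$
If $(Z_n)$ satisfies {\rm(H1)}, every limit value of $(T_n)$ is woven.
\end{theorem}

If $s=k-1$ and the $Z_n$ are smooth, Hurwitz's theorem shows that the limit plaques constructed below are compatible, so the limit is laminar. In higher codimension, laminarity cannot follow from such hypotheses.

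\begin{example}
Choose independent Gaussian vectors $p_0,p_1,\dots$ in $\C^4$. As $\eps\to0$, the rational curve $\zeta\mapsto[\sum_{i\le n}\eps^{i^2}\zeta^ip_i]$ of $\P^3$, which is almost surely smooth, tends to the union of the lines $(p_{i-1}p_i)$. These lines equidistribute. So the square of the Fubini--Study form is a limit of normalized smooth rational curves. It is not laminar, since it is strictly positive.
\end{example}

The proof of Theorem~\ref{size} rests on two lemmas. The first is a form of the classical theorem of Hartogs and Oka on the distance to the boundary.

\begin{lemma}\label{oka}
Let $g$ be holomorphic on a ball $V\subset\C^s$, with $\hat g(V)\subset\cU_j$. Let $\rho(a)$ be the value of $\rho_j$ at the germ of its graph over $a$. Then $\rho$ is $1$-Lipschitz, $|d\rho|=1$ almost everywhere, and $-\log\rho$ is plurisubharmonic.
\end{lemma}

\begin{proof}
Intersections of balls are connected, so the extension of $g$ to $\Ball(a,\rho(a))$ agrees with $g$ where both are defined. Hence $\rho(a')\ge\rho(a)-|a-a'|$. There is a point $p$ of the boundary sphere near which this extension cannot be continued with $\hat g$ in $\cU_j$. Otherwise the local continuations would glue to give a larger ball. So $\rho$ decreases at unit speed from $a$ towards $p$, and $|d\rho|=1$ wherever $\rho$ is differentiable.

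Let $\zeta\mapsto a(\zeta)$, $|\zeta|\le1$, be an affine disc in $V$. Let $P$ be a polynomial with $|e^P|<\rho\circ a$ on the unit circle. Expand
$$\hat g\big(a(\zeta)+e^{P(\zeta)}v\big)=\sum_qP_q(\zeta,v)$$
in homogeneous polynomials of $v$. They are holomorphic in $\zeta$. For $|v|\le1$, Cauchy's inequality bounds their norms by $1$ on the circle, hence on the disc. So the series converges for $|v|<1$, uniformly in $\zeta$. Its sum lies in the ball $\cU_j$ on the circle, hence on the disc. Thus $|e^P|\le\rho\circ a$ on the disc.
\end{proof}

\begin{lemma}\label{sing}
The function $u+2\log J$ is locally bounded above on $Y$.
\end{lemma}

\begin{proof}
Here the constants may depend on $\varphi$. Let $y\in Y^\circ$ vary in a compact subset of a chart. Choose $j$ with $\hat\varphi(y)\in\frac14\cU_j$, and set $p:=z\circ\varphi$. Then $\delta:=|\det Dp(y)|$ is comparable to $J(y)$, and $\|Dp(y)^{-1}\|\le C/\delta$. On $\Ball(y,\eps\delta)$ we have $Dp(y)^{-1}Dp=\mathrm{Id}+O(\eps)$. For a small fixed $\eps$, the map $p$ is therefore injective on this ball and covers $\Ball(p(y),c\delta^2)$. The entries of the slope are quotients of $s\times s$ minors of $D\varphi$ by $\det Dp$. These minors are $O(\delta)$ and vary by $O(\eps\delta)$, so the slope varies by $O(\eps)$. Hence $\rho_j\ge c\delta^2$.
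\end{proof}

\begin{proof}[Proof of the inequalities in Theorem~\ref{size}]
Fix $B\ge2$ with $\ddc\tau_j\ge-B\hat\omega$ for all $j$. By Lemma~\ref{oka}, $u$ is locally Lipschitz on $Y^\circ$, and $\ddc u\ge-B\Theta$ there. Let $h$ be a smooth convex function with $0\le h'\le1$. On $Y^\circ$ we have
\begin{equation}\label{convex}
\ddc h(u)+B\Theta\ge h''(u)\,du\wedge d^cu\ge0.
\end{equation}
So $h(u)+B\log J$ is $AB\varphi^*\omega$-plurisubharmonic on $Y^\circ$. By Lemma~\ref{sing} it is locally bounded above on $Y$, and it extends. Hence $h(u)$ is integrable and $\ddc h(u)+B\Theta\ge0$ on $Y$. The choice $h(t)=t$ gives the first inequality.

Now take $h''\ge1/2$ on $[t,t+1]$. By \eqref{convex} and Stokes' formula,
$$\int_{\{t\le u\le t+1\}}du\wedge d^cu\wedge\varphi^*\omega^{s-1}\le2B\kappa(Z).$$
Almost everywhere, $du=-d\rho_j/\rho_j+d(\tau_j\circ\hat\varphi)$ for an index $j$ realizing the maximum. For the metric $\varphi^*\omega$ we have $|d\rho_j|\ge c$. Moreover $1/\rho_j\ge e^u$ and $d\tau_j\wedge d^c\tau_j\le C\hat\omega$. Therefore
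$$e^{2u}\varphi^*\omega^s\le C\,(du\wedge d^cu+\Theta)\wedge\varphi^*\omega^{s-1}.$$
The volume of $\{t\le u\le t+1\}$ is thus at most $Ce^{-2t}\kappa(Z)$. It remains to sum over $t,t+1,\dots$
\end{proof}

The next proposition completes the proof of the theorem. Fix a smooth non-increasing function $\eta$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

\begin{proposition}\label{plaques}
Assume {\rm(H1)} and $T_n\to T$. After extracting a subsequence, there are families of plaques indexed by $b$, with levels $i(b)\ge0$ and finitely many families at each level, and measures $\lambda_{b,n}\to\lambda_b$ on them, such that:
\begin{enumerate}
\item $v_n\lambda_{b,n}$ counts finitely many distinct graphs contained in $Z_n$, and $\int[\Gamma]\,d\lambda_b\le T$;
\item each smooth local branch of $Z_n$ receives total weight $1$, and
$$T_n^I:=\sum_{i(b)\le I}\int\chi[\Gamma]\,d\lambda_{b,n}=\eta(u-I)\,T_n;$$
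\item $T^I:=\lim T_n^I$ satisfies $\|T-T^I\|\le Ce^{-2I}$ and $\|dT^I\|\le Ce^{-I}$.
\end{enumerate}
In particular, the $\lambda_b$ give a representation of $T$.
\end{proposition}

\begin{proof}
Let $(\vartheta_j)$ be a smooth partition of unity on $\Gr$ subordinate to $(\frac14\cU_j)$. Set $r_i:=\eps_0e^{-i}$, with $\eps_0$ small. For each $i$, choose a finite smooth partition of unity $(\vartheta_{i,a})$ of the closed unit ball of $\C^s$, subordinate to balls $\Ball(a,r_i)$. For $b=(i,j,a)$, define on germs
$$\chi_b(\xi):=\big[\eta(u(\xi)-i)-\eta(u(\xi)-i+1)\big]\,\vartheta_j(\hat\xi)\,\vartheta_{i,a}(z(\xi)).$$
The sum of these functions over $i\le I$ is $\eta(u-I)$.

If $\chi_b(\xi)\ne0$, then $\rho_j(\xi)\ge ce^{-i}$. So $\xi$ extends to a graph $\Gamma$ over $\Ball(a,3r_i)$, which lifts into $\frac12\cU_j$ and on which $\rho_j\ge r_i$. Lemma~\ref{oka} and Cauchy's estimates give $|du|\le Ce^u$ along any submanifold. Hence $\chi_b$ has on $\Gamma$ a Lipschitz constant depending only on $b$. If $\xi$ is a branch of $Z_n$, then $\Gamma\subset Z_n$.

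Let $v_n\lambda_{b,n}$ count the distinct plaques $(\Gamma,\chi_b)$ obtained from the branches of $Z_n$. Then (2) holds and $\int[\Gamma]\,d\lambda_{b,n}\le T_n$. In particular, the mass of $\lambda_{b,n}$ is bounded for each $b$. We extract a subsequence along which all these measures converge, and (1) follows by semicontinuity.

The volume estimate gives $\|T_n-T_n^I\|\le Ce^{-2I}$. The current $dT_n^I$ is a finite combination of the currents $d\chi\wedge[\Gamma]$. So it has no mass on the singular set of $Z_n$, and equals $\eta'(u-I)\,du\wedge T_n$. Its mass is at most $Ce^Ie^{-2I}$. This gives (3).
\end{proof}

From now on, we use this representation. The following corollary is in the spirit of Dujardin's results on surfaces \cite{Du05}.

\begin{corollary}\label{saturated}
Let $W$ be a Borel set such that almost every plaque is contained in $W$ or disjoint from $W$. Then $\one_WT$ is closed.
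\end{corollary}

\begin{proof}
We have $d(\one_WT^I)=\sum_{i(b)\le I}\int\one_W\,d\chi\wedge[\Gamma]\,d\lambda_b=\one_W\,dT^I$. The mass of this current tends to $0$.
\end{proof}

\section{Geometric intersection}

Let $(Z_n)$ and $(Z'_n)$ satisfy (H1) and have dimensions $s,s'$, with $s+s'=k+m$ and $m\ge0$. Objects attached to the second sequence carry a prime. We pass to a subsequence along which $T_n\to T$, $R_n\to R$, $T'_n\to T'$, $R'_n\to R'$, and Proposition~\ref{plaques} applies to both sequences. Note that $T\wedge\omega\le R$ and $T'\wedge\omega\le R'$.

\begin{theorem}\label{inter}
Assume that
$$\text{\rm(H2)}\qquad \cE(R,T')<\infty\quad\text{and}\quad\cE(R',T)<\infty.$$
Then almost every pair of plaques meets properly, the product $T\wedge T'$ exists, and
\begin{equation}\label{geom}
T\wedge T'=\sum_{b,b'}\iint\chi\chi'\;\Gamma\cdot\Gamma'\;d\lambda_b\,d\lambda'_{b'}.
\end{equation}
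In particular, the right-hand side is closed and has class $\{T\}\smile\{T'\}$. If $m=0$, then $(v_nv'_n)^{-1}Z_n\cdot Z'_n$ converges to $T\wedge T'$.

Hypothesis {\rm(H2)} holds when $T$ and $T'$ have bounded super-potentials.
\end{theorem}

Hypothesis (H2) asks for the convergence of $\int N_\eps\,d\eps/\eps$. It cannot be relaxed to $N_\eps\to0$, nor even to $N_\eps=O(1/|\log\eps|)$.

\begin{example}\label{solenoid}
In $\P^2$, let $Z'_n$ be the line $L=\{w=0\}$. Set $Q:=100$, and let $Z_n$ be the rational curve of degree $Q^n$ parametrized, generically injectively, by
$$\varphi_n(\zeta)=(z,w)=\Big(\sum_{j=1}^nQ^{-j}\zeta^{Q^{n-j}},\ \zeta^{Q^n}\Big).$$
On $Z_n$ we have $|z|\le\sum_{j\ge1}Q^{-j}|w|^{Q^{-j}}$. So the supports of $T$ and $R$ meet $L$ at most at $0$. Hence $T\wedge[L]$ is defined in the classical sense and equals $\delta_0$. Also $\cE(R',T)<\infty$, since $R'$ is a smooth measure on $L$.

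For $j\le n$, consider the annulus $Q^j\le-\log|w|\le2Q^j$, whose logarithmic width in $\zeta$ is $Q^{j-n}$. There the term of index $j$ is more than twice the sum of all the others, both in $\varphi_n$ and in its derivative. So $\log\|\varphi_n\|$, and the potential $\log\|D\varphi_n\|+O(1)$ of $\Theta$, are both equal to $Q^{n-j}\log|\zeta|+\mathrm{const}+O(1)$ on the annulus. By Jensen's formula, their Laplacians have mass $O(Q^{n-j})$ in the inner disc. The first bound shows that the Lelong number of $T$ at $0$ vanishes. The second gives $R\{|w|<\eps\}=O(1/|\log\eps|)$, hence $N_\eps(R,[L])=O(1/|\log\eps|)$.

As the Lelong number vanishes, the plaques with positive weight at $0$ form a null set, in any representation of $T$. The geometric intersection of $T$ and $[L]$ is therefore zero.
\end{example}

We need an approximation of the diagonal by positive forms.

\begin{lemma}\label{kernel}
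There are smooth positive closed $(k,k)$-forms $D_\ell$ and smooth positive $(k-1,k-1)$-forms $G_\ell$ on $X\times X$, with $G_0=0$, such that for $\eps=2^{-\ell}$:
\begin{enumerate}
\item $D_\ell=D_0-\ddc G_\ell$;
\item $c\,\one_{\{\dist\le c\eps\}}\Omega_\eps^{k-1}\le G_{\ell+1}-G_\ell\le C\,\one_{\{\dist\le C\eps\}}\Omega_\eps^{k-1}$;
\item $D_\ell\ge c\,\Omega_\eps^k$ on $\{\dist\le c\eps\}$, and $D_\ell$ equals a fixed form $D$ on $\{\dist\ge C\eps\}$;
\item if a germ $P$ of $k$-dimensional analytic set meets $\Delta$ only at $p$, with multiplicity $\nu$, then $D_\ell\wedge[P]\to\nu\delta_p+\one_{P\setminus\Delta}D\wedge[P]$ near $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $X\times X$ by finitely many open sets $V_\alpha$, with holomorphic maps $F_\alpha$ to $\C^k$ such that $|F_\alpha|$ is comparable to $\dist$. Near $\Delta$ we take $F_\alpha=x-y$ in a chart, and elsewhere a constant. Let $L$ be a smooth radial plurisubharmonic function on $\C^k$, equal to $\log|\xi|$ for $|\xi|\ge1$ and strictly plurisubharmonic for $|\xi|<1$. Set $L_\eps(\xi):=\log\eps+L(\xi/\eps)$. The difference $L_\eps-L_{\eps/2}$ lies in $[0,\log2]$, vanishes for $|\xi|\ge\eps$, and is at least $c$ for $|\xi|\le\eps/2$.

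The functions $L_\eps\circ F_\alpha$ differ by a bounded amount, uniformly in $\eps$. Choose smooth functions $\sigma_\alpha\le0$, very negative near $\partial V_\alpha$, whose zero sets in the $V_\alpha$ cover $X\times X$. The regularized maximum \cite[Ch.~I, \S5]{De} of the functions $L_\eps\circ F_\alpha+\sigma_\alpha$ is a smooth function $\phi_\ell$. For a large fixed $A'$, the form $\theta_\ell:=A'\Omega+\ddc\phi_\ell$ dominates $\Omega$ plus a convex combination of the forms $\ddc(L_\eps\circ F_\alpha)$.

On $\{\dist\le c\eps\}$, we thus have $\theta_\ell,\theta_{\ell+1}\ge c\Omega_\eps$ and $\phi_\ell-\phi_{\ell+1}\ge c$. On $\{\dist\ge C\eps\}$, the function $\phi_\ell$ equals the function $\phi$ constructed from the $\log|F_\alpha|$. On $\{\dist\le C\eps\}$ we have $\theta_\ell,\theta_{\ell+1}\le C'\Omega_\eps$, since $\ddc L_\eps$ and $dL_\eps\wedge d^cL_\eps$ are $O(\eps^{-2})$. So (1)--(3) hold with
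$$D_\ell:=\theta_\ell^k,\qquad G_{\ell+1}-G_\ell:=(\phi_\ell-\phi_{\ell+1})\sum_{j=0}^{k-1}\theta_\ell^j\wedge\theta_{\ell+1}^{k-1-j}.$$
Finally, $\phi_\ell$ decreases to $\phi=\log|x-y|+O(1)$. So (4) follows from Demailly's convergence theorem for isolated poles and his comparison theorem for Lelong numbers \cite[Ch.~III, \S\S4, 7]{De}.
\end{proof}

By (2), for any $R$ and $S$,
\begin{equation}\label{energy}
\cE(R,S)<\infty\iff\sup_\ell\,\langle R\otimes S,G_\ell\wedge\Omega^m\rangle<\infty.
\end{equation}
The key estimate is the first part of the next proposition. It assumes no geometric structure on $S$, and extends Dujardin's semi-geometric intersection \cite{Du22} to any codimension.

\begin{proposition}\label{key}
{\rm(1)} Let $S$ be a positive closed current of dimension $s'$ with $\cE(R,S)<\infty$. There is a constant $C$ such that, for all $\ell\ge0$ and $I\ge1$,
$$\langle(T-T^I)\otimes S,\,D_\ell\wedge\Omega^m\rangle\le C/I.$$
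The same holds with the two factors exchanged.

{\rm(2)} Under {\rm(H2)}, almost every pair of plaques meets properly, and the function $\sup_\ell\int_{\Gamma\times\Gamma'}\chi\chi'D_\ell\wedge\Omega^m$ is $\lambda_b\otimes\lambda'_{b'}$-integrable for all $b,b'$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{inter}]
Let $(\alpha_q)$ be a sequence of continuous real forms such that $\pm\alpha_q\le CD_{\ell(q)}\wedge\Omega^m$ for some indices $\ell(q)$. Suppose that the integrals $\int_{\Gamma\times\Gamma'}\chi\chi'\alpha_q$ converge for almost every pair of plaques. Then
\begin{equation}\label{swap}
\lim_q\,\langle T\otimes T',\alpha_q\rangle=\sum_{b,b'}\iint\Big(\lim_q\int_{\Gamma\times\Gamma'}\chi\chi'\alpha_q\Big)d\lambda_b\,d\lambda'_{b'},
\end{equation}
and the sum converges absolutely. Indeed, for each $b,b'$ we can use dominated convergence, by Proposition~\ref{key}(2). The levels above $I$ contribute $O(1/I)$ uniformly in $q$, by Proposition~\ref{key}(1) and the inequality
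$$T\otimes T'-T^I\otimes T'^I\le(T-T^I)\otimes T'+T\otimes(T'-T'^I).$$

\emph{The product.} Since $N_\eps\le C\int_\eps^{2\eps}N_t\,dt/t$, we have $N_\eps(R,T')\to0$. On a compact set, the mass of $(A_\eps)_*(T\otimes T')\wedge\omega(x)^{m+1}$ is at most $CN_{C\eps}(R,T')$. So every limit of these dilated currents is the pull-back of a current on $X$, which we now identify.

Let $\psi$ be a real test $(m,m)$-form in a chart. Let $\varrho$ be a smooth positive $(k,k)$-form on $\C^k$ of integral $1$, supported in a small ball around $0$. By Lemma~\ref{kernel}(3), the forms $A_\eps^*(\psi\wedge\varrho)$ are dominated as above. For a pair of plaques, $\int_{\Gamma\times\Gamma'}\chi\chi'A_\eps^*(\psi\wedge\varrho)$ is an average of the intersections of $\Gamma$ with small translates of $\Gamma'$. If the pair meets properly, it tends to $\langle\chi\chi'\,\Gamma\cdot\Gamma',\psi\rangle$, by continuity of proper intersections \cite[\S12]{Ch}. So \eqref{swap} gives \eqref{geom}.

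\emph{The intersection points.} Let $m=0$, $\mu:=T\wedge T'$ and $\mu_n:=(v_nv'_n)^{-1}Z_n\cdot Z'_n$. For a continuous function $\psi\ge0$, the sum of $\chi\chi'\psi$ over the isolated points of $\Gamma\cap\Gamma'$, with multiplicities, is lower semicontinuous in the pair of plaques, because isolated intersections persist. Proposition~\ref{plaques} and \eqref{geom} then give $\liminf\langle\mu_n,\psi\rangle\ge\langle\mu,\psi\rangle$. It remains to bound the masses.

Let $0\le h\le1$ be continuous on $X\times X$ and equal to $1$ near $\Delta$. By Lemma~\ref{kernel}(1),(3), there is an $\ell_0$ such that $\langle S,hD_\ell\rangle$ is independent of $\ell\ge\ell_0$, for every positive closed current $S$ of dimension $k$ on $X\times X$. Letting $\ell\to\infty$ and using Lemma~\ref{kernel}(4), we get $\|\mu_n\|\le\langle T_n\otimes T'_n,hD_{\ell_0}\rangle$. With \eqref{swap}, we get in the same way
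$$\langle T\otimes T',hD_{\ell_0}\rangle=\|\mu\|+\int_{(X\times X)\setminus\Delta}hD\wedge(T\otimes T').$$
The last integral tends to $0$ when the support of $h$ shrinks to $\Delta$. So $\limsup\|\mu_n\|\le\|\mu\|$, and $\mu_n\to\mu$.

\emph{Bounded super-potentials.} Suppose that $T'$ satisfies \eqref{bounded}. The smooth form $\Phi:=(\pi_2)_*(G_\ell\wedge\Omega^m\wedge\pi_1^*R)$ satisfies
$$\ddc\Phi=(\pi_2)_*\big((D_0-D_\ell)\wedge\Omega^m\wedge\pi_1^*R\big).$$
This is a difference of smooth positive closed forms whose classes do not depend on $\ell$. The coefficients of $G_\ell$ are $O(\dist^{2-2k})$, so $\langle\alpha,\Phi\rangle$ is bounded as well. Hence $\langle T',\Phi\rangle$ is bounded, and $\cE(R,T')<\infty$ by \eqref{energy}. The other energy is treated in the same way.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
(1) Consider the smooth positive forms
$$\Psi_\ell:=(\pi_1)_*(D_\ell\wedge\Omega^m\wedge\pi_2^*S),\qquad\Phi_\ell:=(\pi_1)_*(G_\ell\wedge\Omega^m\wedge\pi_2^*S),$$
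of bidegrees $(s,s)$ and $(s-1,s-1)$. Since $S$ is closed, $\Psi_\ell=\Psi_0-\ddc\Phi_\ell$. Both inequalities of Theorem~\ref{size} now give
$$\int_{Y_n}u\,\varphi_n^*\Psi_\ell=\int_{Y_n}u\,\varphi_n^*\Psi_0-\langle\ddc u,\varphi_n^*\Phi_\ell\rangle\le C\kappa(Z_n)+B\langle R_{Z_n},\Phi_\ell\rangle.$$
We divide by $v_n$, use $1-\eta(u-I)\le u/I$, and let $n\to\infty$ with $\ell$ fixed. We obtain
$$I\,\langle T-T^I,\Psi_\ell\rangle\le C+B\langle R,\Phi_\ell\rangle.$$
The right-hand side is bounded uniformly in $\ell$, by \eqref{energy}.

(2) For $P=\Gamma\times\Gamma'$, let $e(P)$ be the increasing limit of $\int_PG_\ell\wedge\Omega^{m+1}$. We have $(T\otimes T')\wedge\Omega\le R\otimes T'+T\otimes R'$. So Proposition~\ref{plaques}(1), (H2) and \eqref{energy} show that $e$ is $\lambda_b\otimes\lambda'_{b'}$-integrable. Fix a smooth cut-off function $\tilde\chi$ of the base coordinates, depending only on $b,b'$, with $\tilde\chi\ge\chi\chi'$ and compact support on each $P$. By Stokes' formula,
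$$\int_P\tilde\chi D_\ell\wedge\Omega^m=\int_P\tilde\chi D_0\wedge\Omega^m-\int_P\ddc\tilde\chi\wedge G_\ell\wedge\Omega^m\le C+Ce(P).$$
This proves the integrability.

Suppose now that $\Gamma\cap\Gamma'$ contains a local submanifold $M$ of dimension $m+1$. Choose a chart whose first $m+1$ coordinates $x'$ restrict to coordinates on $M$. For every $\eps=2^{-\ell}$, the manifold $A_\eps(P)$ contains $M\times\{0\}$. For almost every $x'$ in a fixed small ball, its slice over $x'$ has dimension $k-1$. This slice is closed in a ball of fixed radius centred at one of its points, namely the one in $M\times\{0\}$. Lelong's inequality bounds its volume from below. By Fubini's theorem and Lemma~\ref{kernel}(2), the integrals $\int_P(G_{\ell+1}-G_\ell)\wedge\Omega^{m+1}$ are then bounded below for large $\ell$. So $e(P)=\infty$, and such pairs form a null set.
\end{proof}

\section{Laminarity of Green currents}

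We consider two classes of maps, and recall the facts that we need.

\smallskip
(a) $f$ is a \emph{regular polynomial automorphism} of $\C^k$, and $X=\P^k$ \cite{Si}. The maps $f^{\pm1}$ have degrees $d_\pm\ge2$ and disjoint indeterminacy sets $I_\pm$. For some $s$, we have $\dim I_+=s-1$, $\dim I_-=k-s-1$ and $d:=d_+^{k-s}=d_-^s$. The sets $K_\pm$ of points with bounded forward, resp. backward, orbit satisfy $\overline K_\pm=K_\pm\cup I_\pm$. The complement of $\overline K_\pm$ is the basin of $I_\mp$ for $f^{\pm1}$. The Green $(1,1)$-currents $S_\pm$ have continuous potentials outside $I_\pm$. Set $T_+:=S_+^{k-s}$ and $T_-:=S_-^s$. Then $T_\pm$ is the only positive closed current of its dimension and of mass $1$ supported in $\overline K_\pm$ \cite{DS09}.

\smallskip
(b) $f$ is an automorphism of $X$ with \emph{simple action on cohomology}: $f^*$ has only one eigenvalue $d$ of maximal modulus on $H^*(X,\C)$, and this eigenvalue is simple. It occurs in $H^{k-s,k-s}$ for some $s$. The main Green currents $T_+$ and $T_-$ have dimensions $s$ and $k-s$, and we normalize them by $\{T_+\}\smile\{T_-\}=1$. They have continuous, bounded super-potentials, and each is the only positive closed current in its class \cite{DS10}.

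\smallskip
In both cases $f^*T_+=d\cdot T_+$ and $f_*T_-=d\cdot T_-$. The probability measure $\mu:=T_+\wedge T_-$ is invariant, and has compact support in $\C^k$ in case (a). It is hyperbolic, with $s$ negative exponents \cite{dT2,DS10}. Let $W^s(x)$ be the set of points $y$ such that $\dist(f^nx,f^ny)$ tends to $0$ exponentially. By Pesin's theorem \cite{BP}, $\mu$-almost every $x$ has the following property.
\begin{enumerate}
\item[(P)] $W^s(x)$ is an injectively immersed complex manifold of dimension $s$. Any subset on which the exponential convergence is uniform lies in an embedded open piece of $W^s(x)$.
\end{enumerate}

A pair of varieties $H_+,H_-$ of dimensions $s,k-s$ is \emph{admissible} if the numbers $a_\pm:=\{H_\pm\}\smile\{T_\mp\}$ are positive and, in case (a), $H_\pm\cap I_\mp=\emptyset$. Such pairs exist whenever $X$ is projective.

\begin{theorem}\label{green}
In cases {\rm(a)} and {\rm(b)}, the currents $T_+$ and $T_-$ are laminar. They have representations whose plaques are open subsets of stable, resp. unstable, manifolds of $\mu$.

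If $(H_+,H_-)$ is admissible, these representations can be chosen so that $\mu$ is their geometric intersection \eqref{geom}, and
$$d^{-n-n'}\,f^{-n}(H_+)\cdot f^{n'}(H_-)\longrightarrow a_+a_-\,\mu\qquad\text{as }n,n'\to\infty.$$
\end{theorem}

Assume first that an admissible pair is given. We check that Theorem~\ref{inter} applies to $Z_n:=f^{-n}(H_+)$ and $Z'_{n'}:=f^{n'}(H_-)$, along any sequences $n,n'\to\infty$. By symmetry, we only discuss $Z_n$.

If $\varphi:Y\to H_+$ parametrizes $H_+$, then $f^{-n}\circ\varphi$ parametrizes $Z_n$. In case (a), this is because $f^{-n}$ is holomorphic outside $I_-$ and $H_+$ has no component at infinity. We have $d^{-n}[Z_n]\to a_+T_+$. In case (b), this follows from the convergence of the classes and the uniqueness of $T_+$. In case (a), it follows from uniqueness because $Z_n$ accumulates only on $\overline K_+$.

There is a $\gamma>0$ such that the class of $(f^{-n})^*\omega^{s-1}$ is $O(d^ne^{-\gamma n})$. In case (a) it is $d_-^{n(s-1)}\{\omega^{s-1}\}$, and in case (b) the spectral radius of $(f^{-1})^*$ on $H^{s-1,s-1}$ is less than $d$. The formula for $\kappa$ then gives (H1). We also get
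\begin{equation}\label{contract}
\int T_+\wedge(f^n)^*\omega\wedge\omega^{s-1}=d^{-n}\int T_+\wedge\omega\wedge(f^{-n})^*\omega^{s-1}=O(e^{-\gamma n}),
\end{equation}
where in case (a) the integrals are taken over $\C^k$.

Hypothesis (H2) is automatic in case (b). In case (a), $R$ is supported in $\overline K_+$. Writing $S_-=\omega+\ddc g$, the current $T_-$ coincides near $\overline K_+$ with $(\omega+\ddc\max(g,-M))^s$ for large $M$. This current has bounded super-potentials, so $\cE(R,T_-)<\infty$.

Theorem~\ref{inter} thus gives the geometric intersection and the convergence. It remains to identify the plaques. The next lemma extends an area argument used on surfaces \cite{Du06}.

\begin{lemma}\label{contracted}
For almost every plaque $\Gamma$ of $T_+$, the differential of $f^n|_\Gamma$ tends to $0$ exponentially, uniformly on compact subsets. In case {\rm(a)}, almost every plaque lies in $\C^k$.
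\end{lemma}

\begin{proof}
In case (a), almost every plaque lies in $\overline K_+$, by Proposition~\ref{plaques}(1). If it met $I_+$, it would contain a disc $h$ meeting $I_+$ only at its centre, with a pole of some order $q\ge1$. On $K_+$ we have $\log^+\|f^{-1}(x)\|=d_-\log^+\|x\|+O(1)$, because $\overline K_+\cap I_-=\emptyset$. So $f^n\circ h$ would have a pole of order $q\,d_-^{-n}$ for all $n$, which is absurd.

Set $e_n:=\int_\Gamma(f^n)^*\omega\wedge\omega^{s-1}$. By \eqref{contract} and Proposition~\ref{plaques}(1), the series $\sum e^{\gamma n/2}e_n$ converges for almost every plaque. Regard $h_n:=f^n|_\Gamma$ as maps from a ball of $\C^s$ to $X$. Suppose that their differentials are unbounded on a compact set. The Brody--Zalcman lemma then gives a non-constant limit $h:\C^s\to X$ of rescalings $h_n(a_n+r_n\,\cdot)$, with $r_n\to0$ and $a_n$ in a compact set. Lelong's monotonicity formula for the positive closed form $h_n^*\omega$ shows that these rescalings have energy $O(e_n)$ on each fixed ball. So $h$ is constant, a contradiction.

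The differentials are therefore locally bounded, and $h_n$ sends balls of a fixed small radius into charts. The sub-mean value inequality gives $\|Dh_n\|^2\le Ce_n$ on compact sets.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{green}]
Every positive closed current $S\le T_+$ is proportional to $T_+$. In case (a), this follows from uniqueness. In case (b), the classes $c_n$ of the currents $d^n(f^n)_*S\le T_+$ are bounded. So $\{S\}=d^{-n}(f^n)^*c_n$ is proportional to $\{T_+\}$, and uniqueness applies again.

Let $\Lambda$ be a $\sigma$-compact set of full $\mu$-measure whose points satisfy (P). The union $W$ of the $W^s(x)$, $x\in\Lambda$, is a Borel set. Indeed, it is a countable union of sets of the form
$$\big\{y:\ \exists x\in\Lambda',\ \forall n\ge0,\ \dist(f^nx,f^ny)\le qe^{-n/q}\big\},$$
with $\Lambda'$ compact and $q$ an integer, and these are closed in the domain of $f$. By Lemma~\ref{contracted}, almost every plaque lies in a single stable set. It is therefore contained in $W$ or disjoint from $W$. By Corollary~\ref{saturated}, $\one_WT_+$ is closed. Being proportional to $T_+$, it equals $0$ or $T_+$.

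We discard the plaques of zero weight. If $\one_WT_+=0$, almost every plaque avoids $\Lambda$, and \eqref{geom} gives $\mu(\Lambda)=0$, which is false. So almost every plaque lies in some $W^s(x)$ with $x\in\Lambda$. If two such plaques meet at a point, they lie in the same $W^s(x)$. By Lemma~\ref{contracted} and (P), their germs at this point lie in one embedded manifold of dimension $s$, so they coincide. By Lemma~\ref{compatible}, $T_+$ is laminar. The same argument applies to $T_-$.

It remains to treat case (b) without an admissible pair. Following \cite{dTD}, we consider $F:=(f,f^{-1})$ on $X\times X$. Its action on cohomology is simple, by the K\"unneth formula. Its main Green currents are $T_+\otimes T_-$ and $T_-\otimes T_+$, and its Green measure is $\mu\otimes\mu$. The pair $(\Delta,\Delta)$ is admissible. By the above, $T_+\otimes T_-$ has a representation whose plaques lie in products $W^s(x)\times W^u(y)$ of Pesin manifolds, with locally uniform exponential convergence. By (P) and a dimension count, each plaque is locally a product $\Gamma_1\times\Gamma_2$ of open pieces of $W^s(x)$ and $W^u(y)$.

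Being locally such a product is a closed condition: it says that $\pi_1$ and $\pi_2$ have ranks at most $s$ and $k-s$ on the plaque. Near a given plaque and a given point of it, the factors $\Gamma_1,\Gamma_2$ are graphs in fixed boxes, and they depend continuously on the plaque. By compactness, a finite partition of unity splits each $\int\chi[\Gamma]\,d\lambda_b$ into integrals of weighted products $\chi[\Gamma_1\times\Gamma_2]$. Now
$$\|T_-\|\,T_+=(\pi_1)_*\big((T_+\otimes T_-)\wedge\pi_2^*\omega^{k-s}\big).$$
Integrating the weights over $\Gamma_2$, we obtain a representation of $T_+$ by the plaques $\Gamma_1$. They are compatible by (P), as before, and Lemma~\ref{compatible} applies. The proof for $T_-$ is the same.
\end{proof}

\end{document}
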